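\documentclass[10pt]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\dbar}{\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Einstein deformations without nondegeneracy]
{Deformation of Einstein metrics on strictly pseudoconvex domains without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
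\subjclass[2020]{Primary 53C25; Secondary 32Q20, 32T15, 32V05, 53C27.}

\begin{document}

\begin{abstract}
Suppose that a smoothly bounded strictly pseudoconvex domain, in any complex manifold of
dimension at least two, has a complete K\"ahler-Einstein metric of negative scalar curvature.
We prove that every partially integrable CR structure near the natural one on the boundary is the
conformal infinity of an asymptotically complex hyperbolic Einstein metric.
The linearized problem need not be invertible: we identify its kernel with a compactly supported
cohomology group, which can be nonzero in every dimension.
Existence is obtained by showing that the obstruction map has degree one.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega$ be a connected, relatively compact domain with nonempty smooth strictly pseudoconvex
boundary in a complex manifold $Y$ of dimension $n\ge2$.
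By Cheng--Yau \cite{CY} and van Coevering \cite{vC}, $\Omega$ has a complete K\"ahler metric $g$
with $\Ric(g)=-(n+1)g$ exactly when its canonical bundle is positive.
This holds when $Y$ is Stein, and also for many neighborhoods of exceptional sets.
The metric is unique, and we call it the Cheng--Yau metric.
It is asymptotically complex hyperbolic (ACH), and its conformal infinity is the CR structure $J_0$
that $Y$ induces on $\partial\Omega$.

One would like to know whether the structures near $J_0$ also bound Einstein ACH metrics.
Roth \cite{Roth} and Biquard \cite{Biq} showed that they do if $g$ is \emph{nondegenerate}, which means
that the $L^2$ kernel $\cK$ of the linearized gauged Einstein operator, the \emph{obstruction space}, is zero.
This covers the ball.
Matsumoto \cite{Mat} proved nondegeneracy for domains in Stein manifolds of dimension $n\ge3$, and posed
the case $n=2$ as a problem \cite[Section 4]{Survey}.
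On the other hand, the arXiv version of a paper of Biquard and Rollin \cite[Section 1.1]{BR} states, with no
restriction on $n$, that an ACH K\"ahler-Einstein metric is nondegenerate whenever the compactly supported
cohomology $H^{0,1}_c(\Omega;T^{1,0})$ vanishes.
All of these results reach existence through $\cK=0$.
Our main theorem needs no such hypothesis.

\begin{thm}\label{thm:main}
Let $\Omega$ be a smoothly bounded strictly pseudoconvex domain in a complex manifold of dimension $n\ge2$,
and suppose that it carries a Cheng--Yau metric $g$.
Then every partially integrable CR structure $J$ on $\partial\Omega$ that is sufficiently
$C^{2,\alpha}$-close to $J_0$ is the conformal infinity of an Einstein ACH metric on $\Omega$.
These metrics can be chosen to converge to $g$ in $C^{2,\alpha}$ as $J\to J_0$.
Moreover, $g$ itself is locally unique.
\end{thm}

The contact distribution is kept fixed throughout.
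An Einstein ACH metric is called \emph{locally unique} if all Einstein metrics close to it in a weighted
space $C^{2,\alpha}_{\delta_0}$, $\delta_0>0$, are its pullbacks by diffeomorphisms inducing the identity on
$\partial\Omega$.
When $\cK=0$, the metrics for $J\ne J_0$ are locally unique as well, by \cite{Biq}.
When $\cK\neq0$ we make no uniqueness claim for $J\ne J_0$.

Our second result computes $\cK$. It shows that no vanishing theorem could give Theorem \ref{thm:main}.

\begin{thm}\label{thm:kernel}
For $(\Omega,g)$ as above, there is a real linear isomorphism
\[
  \cK\cong H^{0,1}_c(\Omega;T^{1,0}).
\]
This space is zero if $\Omega$ contains no compact complex hypersurface.
For each $n\ge2$, there are domains for which it is nonzero.
\end{thm}

In particular the main theorem of \cite{Mat}, uniqueness included, is true for $n=2$.
The implication ``$H^{0,1}_c=0\Rightarrow\cK=0$'' is the statement of \cite{BR} quoted above; we prove it
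here but do not claim it as new.
For resolutions of surface singularities, the corresponding local cohomology group was studied by
Wahl \cite{Wahl}.

We now describe the proof of Theorem \ref{thm:main}.
A Lyapunov--Schmidt reduction turns the Einstein equation into an equation $\Theta(J,s)=0$, where
$\Theta(J,\cdot)$ maps a ball in $\cK$ into $\cK$.
A degenerate solution of such an equation may disappear under perturbation.
In the real hyperbolic setting, where degree theory was introduced by Anderson, the AdS--Schwarzschild
family folds back in this way \cite[Section 7]{And}.
We show that for a Cheng--Yau metric the origin is an isolated zero of $\Theta(J_0,\cdot)$ of degree one.
The reason is that this map is approximately the gradient of a relative Einstein--Hilbert functional $\cF$,
for which we prove
\begin{equation}\label{eq:intro}
  \cF\ge\tfrac14\norm{\nabla^{g'}\omega'}^2-C\norm{\Scal(g')-\Scal(g)}^2
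\end{equation}
at every metric $g'$ near $g$.
Here $\omega'$ is the fundamental form of an almost complex structure determined from $g'$ by an
elliptic equation.
Inequality \eqref{eq:intro} leaves only K\"ahler-Einstein competitors, and these are excluded by extending
holomorphic functions and using the argument of Yau's Schwarz lemma for volume forms \cite{MY}.

There are several antecedents of \eqref{eq:intro} on compact manifolds.
The second variation at a K\"ahler-Einstein metric was analyzed by Koiso \cite{Koi}, and with
spin$^c$ methods by Dai, Wang and Wei \cite{DWW}, who deduced local extremality when all infinitesimal
complex deformations are integrable.
LeBrun \cite{LeB} obtained global inequalities for $n=2$ from the Seiberg--Witten equations.
The connection that we use appears in the work of Taubes \cite{Tau} and Gauduchon \cite{Gau}, and
Lemma \ref{lem:identity} is a version of known scalar curvature identities such as Blair's \cite{Bla}.
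What we add is the choice of almost complex structure in Lemma \ref{lem:choice}.
It controls the terms of unfavorable sign in every dimension, with no integrability assumption.

Section \ref{sec:prelim} collects the known facts that we use.
Theorem \ref{thm:kernel} is proved in Section \ref{sec:kernel}, inequality \eqref{eq:intro} in
Section \ref{sec:functional}, and rigidity among K\"ahler metrics in Section \ref{sec:rigidity}.
The degree is computed in Section \ref{sec:proof}.
In the appendix, the same method shows that on a compact manifold all Einstein metrics near a negative
K\"ahler-Einstein metric are K\"ahler.

\section{Cheng--Yau metrics and the gauged Einstein equation}\label{sec:prelim}

We write $\mu=n+1$. The complex structure of $Y$ is $I$, and $\omega=g(I\cdot,\cdot)$.
Fix a Hermitian metric $e$ on $Y$ and a smooth defining function $\varphi$, positive on $\Omega$, and put
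$x=\varphi^{1/2}$. A norm $\norm{\cdot}$ without subscript is an $L^2$ norm.

\subsection{The domain and its metric}

Let $\Omega'\supset\overline\Omega$ be a strictly pseudoconvex domain obtained by adding a thin collar
$\{-\varepsilon<\varphi\le0\}$ to $\Omega$.
By Grauert \cite{Gra} and Narasimhan \cite{Nar}, its Remmert reduction is a proper holomorphic surjection
\[
  \pi\colon\Omega'\to W'\subset\C^N
\]
onto a closed normal subvariety.
The union $E\subset\Omega$ of the positive-dimensional compact subvarieties is a compact analytic set,
possibly empty; $\pi(E)$ is finite; and $\pi$ maps $\Omega'\setminus E$ biholomorphically onto
$W'\setminus\pi(E)$. The open subset $W=\pi(\Omega)$ is Stein and irreducible.

The following properties of $g$ come from its construction and boundary regularity; see \cite{CY},
\cite{LM}, \cite[Section 3]{vC} and \cite[Section 1]{Mat}.
At the boundary, $\omega=i\partial\dbar(-\log\varphi)+o(1)$ with respect to $g$. Hence
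\begin{equation}\label{eq:size}
  \abs{v}_g^2\asymp\varphi^{-1}\abs{v}_e^2+\varphi^{-2}\abs{\partial\varphi(v)}^2\quad(v\in T^{1,0}),
  \qquad dV_g\asymp\varphi^{-n-1}dV_e .
\end{equation}
The form $d\log\varphi$ and its covariant derivatives are bounded.
The geometry of $g$ is bounded: each point is the center of a holomorphic chart onto a fixed ball, in which
$g$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives of each order.
We call these \emph{uniform charts}.

Fix $\alpha\in(0,1)$. The H\"older and Sobolev spaces of $g$ are denoted by $C^{k,\alpha}$ and $H^k$, and
$C^{k,\alpha}_\delta=x^\delta C^{k,\alpha}$.
By \eqref{eq:size}, $C^{k,\alpha}_\delta\subset H^k$ for $\delta>n$.
By bounded geometry, $C_c^\infty$ is dense in $H^k$, and for $k>n$ the space $H^k$ is a Banach algebra whose
elements are bounded and tend to zero at infinity.

\subsection{Einstein deformations}

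Let $\theta$ be a contact form on $\partial\Omega$ with positive Levi form.
An almost complex structure $J$ on $\ker\theta$ is \emph{partially integrable} if
$L_J=d\theta(\cdot,J\cdot)$ is symmetric.
A metric is \emph{ACH with conformal infinity $J$} if, for a suitable collar and a suitable $\theta$, it differs from
$\frac12(4x^{-2}dx^2+x^{-4}\theta^2+x^{-2}L_J)$ by an element of $C^{2,\alpha}_\delta$ for some $\delta>0$.
The Cheng--Yau metric is ACH with conformal infinity $J_0$.

For a metric $\hat g$ with divergence $\delta_{\hat g}$, set
\[
  \cB_{\hat g}h=\delta_{\hat g}h+\tfrac12d\tr_{\hat g}h,\qquad
  \cE_{\hat g}(h)=\Ric(\hat g+h)+\mu(\hat g+h)+\delta^*_{\hat g+h}\cB_{\hat g}h .
\]
The linearization of $\cE_g$ at $0$ is $P=\frac12(\nabla^*\nabla-2\mathring R)$, and $\cK$ is its $L^2$ kernel.
Fix $\delta_0\in(0,1)$. None of the following statements assumes nondegeneracy.

\begin{prop}[Biquard {\cite[Chapter I]{Biq}}; see also {\cite[Section 1.3]{Mat}}]\label{prop:known}
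\leavevmode
\begin{enumerate}
\item For $J$ in a $C^{2,\alpha}$-neighborhood of $J_0$ there are ACH metrics $g_J$ with conformal infinity $J$,
depending continuously on $J$ in $C^{2,\alpha}$, with $g_{J_0}=g$, such that $(J,h)\mapsto\cE_{g_J}(h)$ is a
smooth map into $C^{0,\alpha}_{\delta_0}$ for small $h\in C^{2,\alpha}_{\delta_0}$.
If $(J,h)$ is a zero near $(J_0,0)$, then $g_J+h$ is Einstein.
\item Each metric close to $g$ in $C^{2,\alpha}_{\delta_0}$ pulls back, by a diffeomorphism inducing the identity
on $\partial\Omega$, to a metric $g+h$ with $h$ small in $C^{2,\alpha}_{\delta_0}$ and $\cB_gh=0$.
\item For $0<\delta<2n$ and $k\ge0$, the map $P\colon C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta$ is Fredholm of
index zero with kernel $\cK$. The Laplacian on functions is an isomorphism between the same spaces.
\end{enumerate}
\end{prop}

The last assertion of (1) is Lemme I.1.4 of \cite{Biq}, and (2) is Proposition I.4.6.
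For $k=0$, (3) is Proposition I.3.5, both operators having indicial radius $n$; Schauder estimates give the
other values of $k$.

\section{The obstruction space and compactly supported cohomology}\label{sec:kernel}

\subsection{Harmonic forms}

Let $\cH$ be the space of $L^2$ harmonic $(0,1)$-forms with values in $T^{1,0}$.
Since $g$ is complete, its elements are killed by $\dbar$ and $\dbar^*$.
The next lemma is Koiso's observation \cite[Section 7]{Koi}, used as in \cite[Section 2.1]{Mat}.

\begin{lem}\label{lem:koiso}
We have $\cK\cong\cH$, and the elements of $\cK$ are trace-free and divergence-free.
\end{lem}

\begin{proof}
The operator $P$ preserves the Hermitian and the anti-Hermitian tensors.
On the former, viewed as $(1,1)$-forms, $2P=\Delta_d+2\mu$, which has no $L^2$ kernel.
Now identify $\wedge^{0,1}\otimes T^{1,0}$ with $\wedge^{0,1}\otimes\wedge^{0,1}$.
The Weitzenb\"ock formula is $2\Delta_{\dbar}=\nabla^*\nabla-2\mathring R$, and by the K\"ahler symmetries
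$\mathring R$ kills skew tensors and has symmetric values.
So the skew part of an element of $\cH$ lies in the $L^2$ kernel of $\nabla^*\nabla$.
It is parallel, and hence zero because the volume is infinite.
Thus taking the $(0,2)$-part identifies $\cK$ with $\cH$.
Anti-Hermitian tensors are trace-free, and $\dbar^*$ corresponds to the divergence.
\end{proof}

\subsection{Computation of the obstruction space}

Let $\mathcal G=\mathcal O(K_Y\otimes(T^{1,0})^*)$.
As $W$ and $W'$ are Stein, for $q\ge1$ both $H^q(\Omega;\mathcal G)$ and $H^q(\Omega';\mathcal G)$ equal the
space of sections of $R^q\pi_*\mathcal G$, a coherent sheaf supported on the finite set $\pi(E)$.
These groups are finite-dimensional, so Serre duality \cite{Ser} applies with $q=n-1\ge1$.
It shows that extension by zero is an isomorphism
\begin{equation}\label{eq:serre}
  H^{0,1}_c(\Omega;T^{1,0})\cong H^{0,1}_c(\Omega';T^{1,0}),
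\end{equation}
both sides being dual to $\Gamma(R^{n-1}\pi_*\mathcal G)$.
If $\Omega$ has no compact hypersurface, the fibers of $\pi$ have dimension less than $n-1$, and these groups
vanish.

\begin{prop}\label{prop:iso}
Orthogonal projection induces an isomorphism $H^{0,1}_c(\Omega;T^{1,0})\to\cH$.
\end{prop}

\begin{proof}
\emph{Injectivity.}
Bochner's formula gives $\norm{\dbar v}^2\ge\mu\norm{v}^2$ for compactly supported sections $v$ of $T^{1,0}$,
and by completeness for all $v$ in the $L^2$ domain of $\dbar$. So $\dbar$ has closed range on sections.
A compactly supported closed form orthogonal to $\cH$ is therefore $\dbar v$ with $v\in L^2$.
Near $\partial\Omega$ the field $v$ is holomorphic, and the mean value inequality in uniform charts shows that
$\abs{v}_g$ is bounded. By \eqref{eq:size}, $\abs{v}_e=O(\varphi^{1/2})$.
The extension of $v$ by zero is thus continuous, and it is holomorphic near $\partial\Omega$ by Rad\'o's theorem.
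It vanishes outside $\Omega$, so $v$ has compact support in $\Omega$.

\emph{Surjectivity.}
Let $\gamma\in\cH$, and fix $a$ with $(n+1)/2<a<n$.
By Lemma \ref{lem:koiso} and Proposition \ref{prop:known}(3), $\abs{\gamma}_g=O(\varphi^a)$, whence
$\abs{\gamma}_e=O(\varphi^{a-1/2})$.
The extension of $\gamma$ by zero to $\Omega'$ is therefore continuous, and $\dbar$-closed as a current.
Compactly supported cohomology can be computed with currents, so \eqref{eq:serre} gives
\[
  \gamma=\gamma_0+\dbar v,
\]
where $\gamma_0$ is smooth and closed with compact support in $\Omega$, and $v$ has compact support in $\Omega'$.
By elliptic regularity $v$ is continuous, and smooth in $\Omega$.
On the collar $\Omega'\setminus\overline\Omega$ it is holomorphic and zero near $\partial\Omega'$.
Hence $v=0$ outside $\Omega$.
It remains to show that $v\in L^2$, for then $\dbar v\perp\cH$ and $\gamma$ is the projection of $\gamma_0$.

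Near a boundary point, choose holomorphic coordinates and a local defining function, again called $\varphi$,
with negative definite real Hessian. This does not affect \eqref{eq:size}.
Let $p\in\Omega$ be close to that point.
Since $n\ge2$, there is a Euclidean unit vector $w$ with $\partial\varphi_p(w)=0$, and then
\[
  \varphi(p+\zeta w)\le\varphi(p)-c\abs{\zeta}^2,\qquad
  \abs{\partial\varphi_{p+\zeta w}(w)}\le C\abs{\zeta}.
\]
The slice $\{\zeta:\varphi(p+\zeta w)>0\}$ is a convex domain on which $\abs{\zeta}\le C\varphi(p)^{1/2}$ and
$\varphi\le\varphi(p)$.
There \eqref{eq:size} gives $\abs{w}_g\le C\varphi^{-1}\varphi(p)^{1/2}$ and
\[
  \abs{\partial v/\partial\bar\zeta}_e=\abs{\gamma(\bar w)}_e
  \le C\varphi^{1/2}\abs{\gamma}_g\abs{w}_g\le C\varphi^{a-1/2}\varphi(p)^{1/2}\le C\varphi(p)^a .
\]
As $v$ vanishes on the boundary of the slice, the Cauchy--Pompeiu formula yields
$\abs{v(p)}_e\le C\varphi(p)^{a+1/2}$.
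So $\abs{v}_g=O(\varphi^{a-1/2})$, which is square integrable because $2a-1>n$.
\end{proof}

\subsection{Degenerate examples}

We write line bundles and divisors additively.
Take an abelian variety $Z$ of dimension $n-1$, a very ample line bundle $L$ on it, and a smooth divisor
$B\in\abs{2L}$.
Complete the total space of $-L$ to a $\mathbb P^1$-bundle over $Z$.
Let $E_0$ be the zero section and $E_1$ the preimage of $B$.
The zero and infinity sections of $E_1\to B$ satisfy $B_0=B_\infty-L$.

Blow up the ambient manifold along $B_\infty$.
The strict transform of $E_1$ is isomorphic to $E_1$, and its normal bundle is twisted by $-B_\infty$.
Do this three times in all, each time along the copy of $B_\infty$ in the strict transform.
In the resulting manifold $Y$, keeping the names $E_0$ and $E_1$, we have
\[
  E_0|_{E_0}=-L,\qquad E_1|_{E_0}=2L,\qquad E_0|_{E_1}=B_\infty-L,\qquad E_1|_{E_1}=2L-3B_\infty .
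\]
Put $A=5E_0+2E_1$. Since $K_{E_0}=0$ and $K_{E_1}=2L-B_0-B_\infty$, adjunction gives
\[
  K_Y|_{E_0}=-A|_{E_0}=L,\qquad K_Y|_{E_1}=-A|_{E_1}=B_\infty+L .
\]
Both are ample, the second being the tautological bundle of the ample vector bundle $(L\oplus2L)|_B$.
An effective compact divisor with ample conormal bundle is exceptional \cite[Section 3]{Gra}, so
$E=E_0+E_1$ can be contracted to a point.
As $K_Y$ is ample on $E$, it is relatively ample over a neighborhood of this point.
The preimage $\Omega$ of a small ball is then a strictly pseudoconvex domain with positive canonical bundle,
and it has a Cheng--Yau metric.

The tangent lines to the fibers of the $\mathbb P^1$-bundle along $E_0$, and to the fibers of $E_1\to B$ along
$E_1$, form a line subbundle $\ell\subset T^{1,0}Y|_E$. We compute
\[
  \ell(E)|_{E_0}=-L-L+2L=0,\qquad
  \ell(E)|_{E_1}=(2B_\infty-L)+(B_\infty-L)+(2L-3B_\infty)=0 .
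\]
Each component of $E_1$ meets $E_0$ transversally in a connected set, so the trivializations can be matched.
Thus $T^{1,0}(E)|_E$ has a nonzero holomorphic section.
Since $T^{1,0}(E)$ has no nonzero holomorphic section with compact support in $\Omega$, the sequence
$0\to T^{1,0}\to T^{1,0}(E)\to T^{1,0}(E)|_E\to0$ embeds $H^0(E;T^{1,0}(E)|_E)$ into
$H^{0,1}_c(\Omega;T^{1,0})$.
This completes the proof of Theorem \ref{thm:kernel}.

\section{A lower bound for the Einstein--Hilbert functional}\label{sec:functional}

In this section we use only that $g$ is a complete K\"ahler metric of bounded geometry with $\Ric(g)=-\mu g$,
$\mu>0$. Fix an integer $m\ge n+4$. For $g'=g+h$ we write $\sigma=\Scal(g')+2n\mu$.

\begin{prop}\label{prop:functional}
On a neighborhood of $0$ in $H^m(S^2T^*\Omega)$ there is a smooth function $\cF$ with $\cF(0)=0$ and
\begin{equation}\label{eq:variation}
  d\cF_h(\dot h)=\int_\Omega\ip{\Ric(g')+\mu g'-\tfrac12\sigma g',\dot h}_{g'}\,dV_{g'} .
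\end{equation}
For each $h$ in this neighborhood there is a $g'$-orthogonal almost complex structure $I'$, with
$\norm{I'-I}_{H^m}\le C\norm{h}_{H^m}$, whose fundamental form $\omega'$ satisfies
\begin{equation}\label{eq:lower}
  \cF(h)\ge\tfrac14\norm{\nabla^{g'}\omega'}^2-C\norm{\sigma}^2 .
\end{equation}
\end{prop}

\subsection{A pointwise identity}

In this subsection $(g,I,\omega)$ is an arbitrary almost Hermitian structure.
Norms of forms are normalized so that $\abs{\omega}^2=n$.
On $(0,q)$-forms, $\dbar$ denotes the $(0,q+1)$-component of $d$, and $\dbar^*$ is its formal adjoint. Put
\[
  \tau=(d\omega)^{0,3}.
\]
The canonical spin$^c$ structure \cite[Appendix D]{LaM} has spinor bundle $\bigoplus_q\wedge^{0,q}$, and a real
$1$-form acts by $\xi\cdot=\sqrt2(\xi^{0,1}\wedge{}-\iota_{\xi^\sharp})$.
The form $\omega$ acts on $\wedge^{0,q}$ as $i(2q-n)$.
If $\psi=1\in\wedge^{0,0}$ and $\kappa$ is a real $2$-form, then
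\begin{equation}\label{eq:clifford}
  \kappa\cdot\psi=2\kappa^{0,2}-i\ip{\kappa,\omega}\psi .
\end{equation}
A unitary connection $A$ on the determinant bundle $\wedge^{0,n}$ determines, with the Levi-Civita connection,
a spinor connection $\nabla$ and a Dirac operator $D_A$.
Differentiate $(\omega+in)\cdot\psi=0$.
Since $\nabla_X\omega$ has type $(2,0)+(0,2)$, we find from \eqref{eq:clifford} that
\begin{equation}\label{eq:nablapsi}
  \nabla_X\psi\equiv\tfrac i2(\nabla_X\omega)^{0,2}\pmod{\psi},
  \qquad\text{and so}\qquad\abs{\nabla\omega}^2\le8\abs{\nabla\psi}^2 .
\end{equation}
It follows that $D_A\psi\in\wedge^{0,1}\oplus\wedge^{0,3}$, with $(0,3)$-part $i\tau/\sqrt2$.
Replacing $A$ by $A+ia$, with $a$ real, adds $\frac i2a\cdot\psi=ia^{0,1}/\sqrt2$ to $D_A\psi$.
Hence there is a unique $A$ such that
\begin{equation}\label{eq:A}
  D_A\psi=i\tau/\sqrt2 .
\end{equation}
We always use this connection, and we set $\rho=iF_A$, a closed real $2$-form.
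In the K\"ahler case $\nabla\psi=0$, $D_A=\sqrt2(\dbar+\dbar^*)$, and $\rho$ is the Ricci form.

\begin{lem}\label{lem:identity}
At every point, $2\ip{\rho,\omega}=\Scal+4\abs{\nabla\psi}^2-2\abs{\tau}^2$.
\end{lem}

\begin{proof}
Apply the Lichnerowicz formula $D_A^2=\nabla^*\nabla+\frac14\Scal+\frac12F_A\cdot{}$ to $\psi$, and take the real
inner product with $\psi$.
The difference $\re\ip{D_A^2\psi,\psi}-\abs{D_A\psi}^2$ is the divergence of the vector field
$\xi\mapsto\re\ip{\xi\cdot D_A\psi,\psi}$. This field is zero because $D_A\psi\in\wedge^{0,3}$.
So the left side gives $\frac12\abs{\tau}^2$.
On the right, $\re\ip{\nabla^*\nabla\psi,\psi}=\abs{\nabla\psi}^2$ because $\abs{\psi}=1$, and
$\ip{F_A\cdot\psi,\psi}=-\ip{\rho,\omega}$ by \eqref{eq:clifford}.
\end{proof}

\subsection{Choice of the almost complex structure}

We return to the K\"ahler-Einstein structure $(g,I,\omega)$.
For a $(0,2)$-form $\beta$, let $S_\beta$ be the skew endomorphism anticommuting with $I$ for which
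$g([S_\beta,I]\cdot,\cdot)=\beta+\bar\beta$. For small $h,\beta\in H^m$, put
\[
  U=(1+g^{-1}h)^{-1/2}\exp S_\beta,\qquad g'=g+h,\qquad I'=UIU^{-1}.
\]
Then $U$ is an isomorphism of Hermitian bundles $(T\Omega,g,I)\to(T\Omega,g',I')$, and we use it to identify the
associated bundles.
From now on $\psi$, $\tau$, $\rho$, $\nabla$, $\dbar$, types and norms refer to $(g',I',\omega')$. Define
\[
  \eta=-\rho/\mu,\qquad b=\eta-\omega' .
\]
After transport by $U$, the two Levi-Civita connections differ by a universal smooth function of the $1$-jet of
$(h,\beta)$. The same holds for the difference $ia$ of the two connections defined by \eqref{eq:A}, and
\begin{equation}\label{eq:eta}
  \rho=-\mu\omega-da,\qquad \eta=\omega+da/\mu .
\end{equation}
Thus $\nabla\psi$, $\tau$, $b$ and $\dbar^*\tau$ are smooth functions of the $2$-jet of $(h,\beta)$ that vanish at
the zero jet. Since $m-2>n$, they define smooth maps into $H^{m-2}$.
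So does $\rho^{0,2}=-\mu b^{0,2}$.

\begin{lem}\label{lem:choice}
For each small $h\in H^m$ there is $\beta$ with $\norm{\beta}_{H^m}\le C\norm{h}_{H^m}$ such that
\begin{equation}\label{eq:choice}
  \rho^{0,2}+\dbar^*\tau=0 .
\end{equation}
For this choice,
\begin{equation}\label{eq:bad}
  \norm{\tau}^2+\mu\norm{b^{0,2}}^2\le C\norm{h}_{H^m}\norm{\nabla\psi}^2 .
\end{equation}
\end{lem}

\begin{proof}
We linearize \eqref{eq:choice} along the path $(0,t\beta)$, on which the metric is fixed and
$\omega_t=\omega+t(\beta+\bar\beta)+O(t^2)$. Clearly $\dot\tau=\dbar\beta$.

The spin lift of $\exp(tS_\beta)$ identifies the spinor bundles of $I_t$ and $I$ as Clifford modules.
The canonical spinor of $I_t$ becomes a spinor $\psi_t$ with $\dot\psi\in\wedge^{0,2}$.
Differentiating $(\omega_t+in)\cdot\psi_t=0$ gives $\dot\psi=\frac i2\beta$.
The $(0,1)$-part of the derivative of \eqref{eq:A} is then
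$\frac{i}{\sqrt2}(\dbar^*\beta+\dot a^{0,1})=0$.
The $(0,2)$-part of $\rho_t$ with respect to $I_t$ is the same as that of
\[
  \rho_t+\mu\omega_t=t\bigl(\mu(\beta+\bar\beta)-d\dot a\bigr)+O(t^2),
\]
so its derivative is $\mu\beta+\dbar\dbar^*\beta$.
The linearization of \eqref{eq:choice} in $\beta$ is therefore $\Delta_{\dbar}+\mu$.
This is an isomorphism $H^m\to H^{m-2}$, because $\mu>0$ and the geometry is bounded.
The implicit function theorem gives $\beta$.

Next take the $(0,3)$-part of $d(\omega'+b)=0$. The derivative of a $(2,0)$-form has no such part, so
\[
  \tau+\dbar b^{0,2}=-(db^{1,1})^{0,3}.
\]
The right side is an algebraic contraction of $b^{1,1}$ with the Nijenhuis tensor, and its norm is at most
$C\abs{b}\abs{\nabla\omega'}$. Also $\abs{\tau}\le C\abs{\nabla\omega'}$.
Equation \eqref{eq:choice} says that $\dbar^*\tau=\mu b^{0,2}$. Taking the $L^2$ product with $\tau$, we get
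\[
  \norm{\tau}^2+\mu\norm{b^{0,2}}^2\le C\sup\abs{b}\,\norm{\nabla\omega'}^2 .
\]
Now \eqref{eq:bad} follows from \eqref{eq:nablapsi} and $\sup\abs{b}\le C\norm{h}_{H^m}$.
\end{proof}

\subsection{The estimate}

\begin{proof}[Proof of Proposition \ref{prop:functional}]
For arbitrary small $(h,\beta)$, consider the top-degree form
\begin{equation}\label{eq:Lambda}
  \Lambda=(2\mu-\sigma)\,dV_{g'}-2\mu\,\eta^n/n! .
\end{equation}
Lemma \ref{lem:identity} reads
\begin{equation}\label{eq:trace}
  -2\mu\ip{b,\omega'}=\sigma+4\abs{\nabla\psi}^2-2\abs{\tau}^2 ,
\end{equation}
and expanding $(\omega'+b)^n$ gives
\[
  \eta^n/\omega'^n=1+\ip{b,\omega'}+\tfrac12\ip{b,\omega'}^2-\tfrac12\abs{b^{1,1}}^2+\abs{b^{0,2}}^2+O(\abs{b}^3).
\]
Since $\abs{b}^2=\abs{b^{1,1}}^2+2\abs{b^{0,2}}^2$, we obtain
\begin{equation}\label{eq:expansion}
  \frac{\Lambda}{dV_{g'}}=4\abs{\nabla\psi}^2+\mu\abs{b}^2
  -2\abs{\tau}^2-4\mu\abs{b^{0,2}}^2-\mu\ip{b,\omega'}^2+O(\abs{b}^3).
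\end{equation}
The right side is a polynomial in $\nabla\psi$, $\tau$, $b$ without constant or linear terms.
Hence $\cF=\int_\Omega\Lambda$ converges, is smooth in $(h,\beta)\in H^m\times H^m$, and vanishes at the origin.

Under a compactly supported variation of $(h,\beta)$, the form $\eta^n$ changes by the differential of a
compactly supported form, by \eqref{eq:eta}.
The first term of \eqref{eq:Lambda} is $-(\Scal(g')+(2n-2)\mu)\,dV_{g'}$.
The usual first variation formula therefore gives \eqref{eq:variation} for such variations, and by density for
all variations. In particular $\cF$ does not depend on $\beta$.

Now choose $\beta$ by Lemma \ref{lem:choice}, and put $\varepsilon=\norm{h}_{H^m}$.
The quantities $\abs{b}$ and $\abs{\nabla\psi}$ are at most $C\varepsilon$, so \eqref{eq:trace} gives
$\ip{b,\omega'}^2\le C\sigma^2+C\varepsilon\abs{\nabla\psi}^2$.
Integrating \eqref{eq:expansion} and using \eqref{eq:bad}, we get
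\[
  \cF(h)\ge(4-C\varepsilon)\norm{\nabla\psi}^2+(\mu-C\varepsilon)\norm{b}^2-C\norm{\sigma}^2 .
\]
For small $\varepsilon$, this and \eqref{eq:nablapsi} imply \eqref{eq:lower}.
\end{proof}

\section{Rigidity among K\"ahler metrics}\label{sec:rigidity}

From now on $\delta=n+1$. Thus $n<\delta<2n$ and $\delta>2$.

\begin{prop}\label{prop:rigidity}
Let $g_j=g+h_j$ be smooth metrics with $\Ric(g_j)=-\mu g_j$ and $\cB_gh_j=0$, where $h_j\to0$ in
$C^{m,\alpha}_\delta$.
Suppose that $g_j$ is K\"ahler for a complex structure $I_j$, and that $I_j-I\to0$ in $H^m$.
Then $h_j=0$ for all large $j$.
\end{prop}

\begin{proof}
A subscript $j$ marks objects defined by $(g_j,I_j)$, and $j$ is always large.

\emph{Step 1: holomorphic functions.}
The components of $\pi$ are bounded and holomorphic on $\Omega$, so they are $g$-harmonic with bounded covariant
derivatives. Hence $\Delta_j\pi=(\Delta_j-\Delta)\pi\to0$ in $C^{0,\alpha}_\delta$.
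The operators $\Delta_j\colon C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ converge to the isomorphism $\Delta$.
So there are $u_j\to0$ in $C^{2,\alpha}_\delta$ such that $\pi_j=\pi-u_j$ is $g_j$-harmonic.
We claim that $\pi_j$ is $I_j$-holomorphic.

Let $f$ be a component of $\pi_j$, and put $\vartheta=\partial_j\bar f$.
This form is harmonic by the K\"ahler identities, and it is in $L^2$ because $I_j-I$ and $du_j$ are.
By completeness it is closed, and hence holomorphic.
As $I_j-I$ and its first derivatives tend to zero at infinity, $-\log\varphi$ is strictly
$I_j$-plurisubharmonic on $\{-\log\varphi\ge T\}$ for some $T$.
Let $\phi=\chi(-\log\varphi)$, where $\chi$ is smooth and convex, $\chi=0$ on $(-\infty,T]$, and $\chi'=1$ on
$[T+1,\infty)$. The first two derivatives of $\phi$ are bounded.
Thus $i\dbar_j\phi\wedge i\vartheta\wedge\bar\vartheta\wedge\omega_j^{n-2}$ and its differential are integrable,
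and Gaffney's Stokes theorem \cite{Gaf} gives
\[
  \int_\Omega i\partial_j\dbar_j\phi\wedge i\vartheta\wedge\bar\vartheta\wedge\omega_j^{n-2}=0 .
\]
The integrand is nonnegative, and near $\partial\Omega$ it is positive wherever $\vartheta\ne0$.
So $\vartheta$ vanishes on an open set, and hence everywhere. This proves the claim.

\emph{Step 2: a bimeromorphic map.}
If an entire function $G$ vanishes on $W'$, then $G\circ\pi_j$ is holomorphic and tends to zero at
$\partial\Omega$, so it is zero. Therefore $\pi_j(\Omega)\subset W'$.

Fix a compact neighborhood $K\subset\Omega$ of $E$.
The closure of $\pi(\Omega\setminus K)$ is compact in the manifold $W'\setminus\pi(E)$.
Hence $\Phi_j=\pi^{-1}\circ\pi_j$ is defined on $\Omega\setminus K$, and
$\dist_e(\Phi_j(p),p)\le\varepsilon_j\varphi(p)^{\delta/2}$ with $\varepsilon_j\to0$.
Since $\delta>2$ and $g\le C\varphi^{-2}e$, we have $\Phi_j(p)\in\Omega$ and
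\begin{equation}\label{eq:close}
  \dist_g(\Phi_j(p),p)\le C\varepsilon_j\varphi(p)^{\delta/2-1},\qquad p\in\Omega\setminus K .
\end{equation}
Also $\pi_j(K)\subset W$, because $\pi(K)$ is compact and $W$ is open in $W'$.
So $\pi_j$ maps $\Omega$ into $W$, and it is proper because it has the same boundary values as $\pi$.

Fix $j$, and let $z$ be a uniform chart centered at $p$.
On the ball of half the radius, $\Delta_j(z\circ\Phi_j-z)=(\Delta-\Delta_j)z$.
Both this function and $z\circ\Phi_j-z$ tend uniformly to zero as $p\to\partial\Omega$.
By interior estimates, $z\circ\Phi_j-z\to0$ in $C^1$ on a smaller ball. In particular,
\begin{equation}\label{eq:asymptotic}
  \Phi_j^*\omega=\omega_j+o(1)\quad\text{at }\partial\Omega .
\end{equation}
For $q$ near $\partial\Omega$, we have $\pi(q)\notin\pi_j(K)$, so by \eqref{eq:close} the fiber
$\pi_j^{-1}(\pi(q))$ lies in a ball of small fixed radius about $q$.
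On that ball $\Phi_j$ has degree one over $q$ by \eqref{eq:close}, and positive Jacobian by
\eqref{eq:asymptotic}. The fiber is thus a single point.
A proper holomorphic map between irreducible spaces of equal dimension that is bijective over a nonempty open set
is a modification.
Hence $\Phi_j=\pi^{-1}\circ\pi_j$ is a bimeromorphic map from $(\Omega,I_j)$ to $(\Omega,I)$, and its inverse
satisfies the analogue of \eqref{eq:asymptotic}.

\emph{Step 3: the map is an isometry.}
The map $\Phi_j$ is holomorphic outside an analytic set $\Sigma$ of codimension at least two.
On $\Omega\setminus\Sigma$, put $w=\Phi_j^*\omega^n/\omega_j^n$.
In local coordinates, the logarithm of the density of $\Phi_j^*\omega^n$ is plurisubharmonic, since $\Ric(g)<0$.
Plurisubharmonic functions extend across sets of codimension two, so $w$ is locally bounded near $\Sigma$.
Where $w>0$, the two Einstein equations give $i\partial_j\dbar_j\log w=\mu(\Phi_j^*\omega-\omega_j)$, and so
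\[
  \tr_{\omega_j}(i\partial_j\dbar_j\log w)\ge n\mu(w^{1/n}-1).
\]
Thus $\max(\log w,0)$ is subharmonic off $\Sigma$. Being locally bounded, it extends subharmonically to $\Omega$.
It tends to zero at $\partial\Omega$ by \eqref{eq:asymptotic}, so $w\le1$.
The same argument for the inverse gives $w=1$, and hence $\Phi_j^*\omega=\omega_j$.

So $\Phi_j$ is an isometry between the complements of two proper analytic subsets.
Removing such a subset does not change distances.
By completeness and the Myers--Steenrod theorem, $\Phi_j$ extends to a diffeomorphism of $\Omega$ with
$\Phi_j^*g=g_j$.

\emph{Step 4: the map is the identity.}
By \eqref{eq:close} and the Arzel\`a--Ascoli theorem, each subsequence of $\Phi_j$ has a subsequence converging
locally uniformly to a distance-preserving map of $(\Omega,g)$.
The limit fixes $\Omega\setminus K$ pointwise, so it is the identity.
With \eqref{eq:close}, this shows that $\Phi_j=\exp X_j$ for vector fields $X_j$ that vanish at infinity and
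satisfy $a_j:=\max\abs{X_j}\to0$.

The tension field of the identity map $(\Omega,g)\to(\Omega,g_j)$ is the $g_j$-dual of $-\cB_gh_j=0$.
Therefore $\Phi_j$ is a harmonic map from $(\Omega,g)$ to itself, with uniformly bounded differential.
In uniform charts it is bounded in $C^{2,\alpha}$, and its difference from the identity, which is also harmonic,
solves a homogeneous linear elliptic system with uniformly H\"older coefficients.
This gives $\norm{X_j}_{C^2}\le Ca_j$.
The linearization of the harmonic map equation at the identity is $\nabla^*\nabla-\Ric$, so
\[
  \abs{\nabla^*\nabla X_j+\mu X_j}\le Ca_j^2 .
\]
At a maximum point of $\abs{X_j}$ we have $\ip{\nabla^*\nabla X_j,X_j}\ge0$, and hence $\mu a_j^2\le Ca_j^3$.
So $a_j=0$ and $g_j=g$ for large $j$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\subsection{Finite-dimensional reduction}\label{subsec:reduction}

Let $\Pi$ be the $L^2$ projection onto $\cK$.
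The elements of $\cK$ and their derivatives are $O(x^{2n-\varepsilon})$ for every $\varepsilon>0$.
So $\Pi$ is bounded on all H\"older spaces with weight in $(0,2n)$, and integration by parts gives $\Pi P=0$ on them.
By Proposition \ref{prop:known}(3), $P$ restricts to an isomorphism between the kernels of $\Pi$.
The implicit function theorem then provides, for $J$ near $J_0$ and small $s\in\cK$, a unique small
$h(J,s)\in C^{2,\alpha}_{\delta_0}$ with
\[
  \Pi h(J,s)=s,\qquad \Theta(J,s):=\cE_{g_J}(h(J,s))\in\cK .
\]
Both $h$ and $\Theta$ are continuous.

Write $h_s=h(J_0,s)$, $g_s=g+h_s$ and $\Theta(s)=\Theta(J_0,s)$, and let $\abs{\cdot}$ be the $L^2$ norm on $\cK$.
The map $\cE_g\colon C^{m,\alpha}_\delta\to C^{m-2,\alpha}_\delta$ is real analytic near $0$, since it is a
polynomial in $h$, $\nabla h$, $\nabla^2h$ and $(g+h)^{-1}$ that vanishes at $h=0$.
We can repeat the reduction for $J=J_0$ in these spaces, and uniqueness shows that the result is the same.
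Hence $s\mapsto h_s$ is real analytic with values in $C^{m,\alpha}_\delta\subset H^m$, its derivative at $0$ is the
inclusion, and $\Theta(s)$ is real analytic. Each $h_s$ is smooth by elliptic regularity.

Put $f(s)=\cF(h_s)$ and $\sigma_s=\Scal(g_s)+2n\mu$.

\begin{lem}\label{lem:gradient}
For small $s$ and all $\dot s\in\cK$,
\begin{gather}
  \norm{\cB_gh_s}_{H^1}+\norm{\Ric(g_s)+\mu g_s-\Theta(s)}+\norm{\sigma_s}\le C\abs{s}\abs{\Theta(s)},
  \label{eq:error}\\
  \abs{df_s(\dot s)-(\Theta(s),\dot s)}\le C\abs{s}\abs{\Theta(s)}\abs{\dot s}.\label{eq:gradient}
\end{gather}
\end{lem}

\begin{proof}
Let $\xi=\cB_gh_s$, so that $\Ric(g_s)+\mu g_s+\delta^*_{g_s}\xi=\Theta(s)$.
Apply $\cB_{g_s}$. It kills the first two terms by the Bianchi identity, and $\cB_g\Theta(s)=0$ by
Lemma \ref{lem:koiso}. We obtain
\[
  \tfrac12\bigl((\nabla^{g_s})^*\nabla^{g_s}-\Ric(g_s)\bigr)\xi=(\cB_{g_s}-\cB_g)\Theta(s).
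\]
All norms on $\cK$ are equivalent, so the right side has $L^2$ norm at most $C\abs{s}\abs{\Theta(s)}$.
As $\Ric(g_s)\le-\frac\mu2g_s$, pairing with $\xi$ bounds the first term of \eqref{eq:error}, and hence the second.
The third is bounded by taking the $g_s$-trace, because $\tr_g\Theta(s)=0$.
Finally, the derivative of $h_s$ in the direction $\dot s$ is $\dot s+O(\abs{s}\abs{\dot s})$ in $H^m$.
So \eqref{eq:gradient} follows from \eqref{eq:variation} and \eqref{eq:error}.
\end{proof}

\subsection{The degree}

\begin{prop}\label{prop:degree}
There is $r_0>0$ such that $\Theta(s)\ne-cs$ whenever $0<\abs{s}\le r_0$ and $c\ge0$.
\end{prop}

\begin{proof}
Otherwise $0$ lies in the closure of the semianalytic set
\[
  \{s\ne0:\ (\Theta(s),s)\le0,\ \ (\Theta(s),s)^2=\abs{\Theta(s)}^2\abs{s}^2\}.
\]
By the curve selection lemma \cite{Loj}, there is a real analytic curve $s(t)$ with $s(0)=0$ that lies in this set
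for small $t>0$. Let $k\ge1$ be its order of vanishing.
The angle between $s(t)$ and $\dot s(t)$ tends to zero as $t\to0+$, so \eqref{eq:gradient} gives
\begin{equation}\label{eq:decrease}
  \frac{d}{dt}f(s(t))\le-\tfrac12\abs{\Theta(s(t))}\abs{\dot s(t)}
\end{equation}
for small $t>0$.

Suppose that $\Theta(s(t))$ vanishes to a finite order $l$ at $t=0$.
Then \eqref{eq:decrease} gives $f(s(t))\le-c_0t^{k+l}$ with $c_0>0$.
But \eqref{eq:lower} and \eqref{eq:error} give $f(s(t))\ge-Ct^{2(k+l)}$, which is a contradiction.

Hence $\Theta(s(t))\equiv0$.
By Lemma \ref{lem:gradient}, $g_{s(t)}$ satisfies $\Ric=-\mu g_{s(t)}$, and $\cB_gh_{s(t)}$, $\sigma_{s(t)}$ and
$f(s(t))$ all vanish.
By \eqref{eq:lower}, the almost complex structure attached to $g_{s(t)}$ is parallel.
So $g_{s(t)}$ is K\"ahler, for a complex structure that tends to $I$ in $H^m$.
Proposition \ref{prop:rigidity} now gives $h_{s(t)}=0$ for some small $t>0$.
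Then $s(t)=\Pi h_{s(t)}=0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<r\le r_0$. By Proposition \ref{prop:degree}, the segment joining $\Theta(s)$ to $s$ avoids $0$ when
$\abs{s}=r$. So $\Theta(J_0,\cdot)$ has Brouwer degree one on the ball $\abs{s}<r$.
By continuity the same is true of $\Theta(J,\cdot)$ for $J$ near $J_0$, and this map has a zero $s$ with
$\abs{s}<r$. (If $\cK=0$, simply take $s=0$.)
By Proposition \ref{prop:known}(1), $g_J+h(J,s)$ is an Einstein ACH metric with conformal infinity $J$.
As $r$ can be arbitrarily small, these metrics can be chosen to converge to $g$.

Finally, let an Einstein metric be close to $g$ in $C^{2,\alpha}_{\delta_0}$.
Its Einstein constant is $-\mu$, as one sees at infinity.
By Proposition \ref{prop:known}(2), it pulls back to $g+h$ with $h$ small and $\cE_g(h)=0$.
Then $h=h_s$ and $\Theta(s)=0$ for $s=\Pi h$.
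Proposition \ref{prop:degree} with $c=0$ gives $s=0$, and so $h=0$.
\end{proof}

\appendix
\section{On Einstein deformations of compact K\"ahler-Einstein manifolds}

Koiso \cite{Koi} proved the following under the assumption that all infinitesimal complex deformations are
integrable; see also \cite{DWW}. For $n=2$ it follows from the work of LeBrun \cite{LeB}.
Nagy \cite[Conjecture 1.1]{Nagy} conjectured it for one-parameter families, together with a normal form that we do
not address, and verified his conjecture to third order.

\begin{thm}
Let $g$ be a K\"ahler-Einstein metric of negative scalar curvature on a compact complex manifold.
Then every Einstein metric sufficiently close to $g$ in the $C^\infty$ topology is K\"ahler with respect to some
complex structure.
\end{thm}

\begin{proof}
Write $\Ric(g)=-\mu g$. Proposition \ref{prop:functional} applies as it stands.
The elements of $\ker P$ are trace-free and divergence-free \cite{Koi}, so the construction of $h_s$ in
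Section \ref{subsec:reduction} and Lemma \ref{lem:gradient} hold with the weights omitted.

Rescale the given Einstein metric so that its Einstein constant is $-\mu$.
Since $\cB_g\delta_g^*=\frac12(\nabla^*\nabla+\mu)$ is invertible, a diffeomorphism near the identity brings it to
the form $g+h$ with $h$ small and $\cB_gh=0$. Then $h=h_s$ for a small $s$ with $\Theta(s)=0$.

Here $\cF(h)$ differs by a constant from $\int(2\mu-\sigma)\,dV_{g+h}$, so $f$ is real analytic.
By \eqref{eq:gradient}, $f$ is constant along analytic curves in $\Theta^{-1}(0)$.
The curve selection lemma, applied to $\{\Theta=0,\ f\ne0\}$, shows that $f$ vanishes on $\Theta^{-1}(0)$ near $0$.
Thus $\cF(h)=0$ and $\sigma=0$, and \eqref{eq:lower} shows that $g+h$ is K\"ahler.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M.~T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds},
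Geom. Funct. Anal. \textbf{18} (2008), 305--366.

\bibitem{Biq} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques},
Ast\'erisque \textbf{265} (2000).

\bibitem{BR} O.~Biquard and Y.~Rollin, \emph{Wormholes in ACH Einstein manifolds},
Trans. Amer. Math. Soc. \textbf{361} (2009), 2021--2046; arXiv:math/0609558.

\bibitem{Bla} D.~E. Blair, \emph{The ``total scalar curvature'' as a symplectic invariant and related results},
Proc. 3rd Congress of Geometry (Thessaloniki, 1991), 79--83.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex
manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{vC} C.~van Coevering, \emph{K\"ahler-Einstein metrics on strictly pseudoconvex domains},
Ann. Global Anal. Geom. \textbf{42} (2012), 287--315; arXiv:1101.0186.

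\bibitem{DWW} X.~Dai, X.~Wang and G.~Wei, \emph{On the variational stability of K\"ahler-Einstein metrics},
Comm. Anal. Geom. \textbf{15} (2007), 669--693.

\bibitem{Gaf} M.~P. Gaffney, \emph{A special Stokes's theorem for complete Riemannian manifolds},
Ann. of Math. \textbf{60} (1954), 140--145.

\bibitem{Gau} P.~Gauduchon, \emph{Hermitian connections and Dirac operators},
Boll. Un. Mat. Ital. B (7) \textbf{11} (1997), 257--288.

\bibitem{Gra} H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen},
Math. Ann. \textbf{146} (1962), 331--368.

\bibitem{Koi} N.~Koiso, \emph{Einstein metrics and complex structures}, Invent. Math. \textbf{73} (1983), 71--106.

\bibitem{LaM} H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton Univ. Press, 1989.

\bibitem{LeB} C.~LeBrun, \emph{Four-manifolds without Einstein metrics},
Math. Res. Lett. \textbf{3} (1996), 133--147.

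\bibitem{LM} J.~M. Lee and R.~Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere equation},
Acta Math. \textbf{148} (1982), 159--192.

\bibitem{Loj} S.~\L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.

\bibitem{Mat} Y.~Matsumoto, \emph{Deformation of Einstein metrics and $L^2$ cohomology on strictly pseudoconvex
domains}, Trans. Amer. Math. Soc. \textbf{373} (2020), 5685--5705; arXiv:1603.02216.

\bibitem{Survey} Y.~Matsumoto, \emph{Einstein metrics on strictly pseudoconvex domains from the viewpoint of
bulk-boundary correspondence}, arXiv:1803.10380.

\bibitem{MY} N.~Mok and S.-T. Yau, \emph{Completeness of the K\"ahler-Einstein metric on bounded domains and the
characterization of domains of holomorphy by curvature conditions},
Proc. Sympos. Pure Math. \textbf{39}, Part 1 (1983), 41--59.

\bibitem{Nagy} P.-A. Nagy, \emph{Third order Einstein deformations for K\"ahler-Einstein metrics}, arXiv:2606.04501.

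\bibitem{Nar} R.~Narasimhan, \emph{Imbedding of holomorphically complete complex spaces},
Amer. J. Math. \textbf{82} (1960), 917--934.

\bibitem{Roth} J.~C. Roth, \emph{Perturbations of K\"ahler-Einstein metrics},
Ph.D. thesis, University of Washington, 1999.

\bibitem{Ser} J.-P. Serre, \emph{Un th\'eor\`eme de dualit\'e}, Comment. Math. Helv. \textbf{29} (1955), 9--26.

\bibitem{Tau} C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms},
Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{Wahl} J.~M. Wahl, \emph{Vanishing theorems for resolutions of surface singularities},
Invent. Math. \textbf{31} (1975), 17--41.

\end{thebibliography}

\end{document}
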